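\documentclass[11pt]{amsart}
\usepackage{url, amssymb, enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\id}{id}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}

\title{Leray--Schauder degree in arbitrary topological vector spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 47H11; Secondary 46A16, 55M20, 55M25}

\keywords{Leray--Schauder degree, fixed point index, non-locally convex space, invariance of domain, separation theorem, mean}

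\begin{document}

\begin{abstract}
The Leray--Schauder degree is traditionally built from finite-dimensional approximations of compact maps, which need not exist without local convexity. We construct a degree, with values in the profinite integers, in every Hausdorff topological vector space. It extends the classical degree and yields Borsuk's antipodal theorem, the invariance of domain, and the Jordan--Leray separation theorem in all such spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a real Hausdorff topological vector space and $C\subset E$ a convex set. A continuous map into $C$ is \emph{compact} if its range lies in a compact subset of $C$. A \emph{compact field} on a set $A\subset E$ is a map $\id-f$ where $f\colon A\to E$ is compact. Leray and Schauder~\cite{LS} defined the degree of compact fields in Banach spaces, and Nagumo~\cite{Nagumo} did so in locally convex spaces; see~\cite{GD} for an account. The problem of removing local convexity from this theory goes back to Klee~\cite{Klee}. The available constructions of this kind (see~\cite{AHK, Okon} and the references there) assume some form of \emph{admissibility}, that is, the uniform approximability of compact maps by finite-dimensional ones. An example of Cauty~\cite{Cauty94} shows that this assumption can fail.

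We show that no assumption on the space is needed if the degree is allowed to take values in the ring $\widehat\Z=\varprojlim \Z/m$ of profinite integers, which contains $\Z$. In the following statement, open sets, closures and boundaries are relative to $C$ or to $C\times[0,1]$.

\begin{theorem}\label{thm-index}
To every convex set $C\subset E$, open set $U\subset C$, and compact map $f\colon \overline U\to C$ without fixed points on $\partial U$ one can assign an index $\ind_C(f,U)\in\widehat\Z$ with the following properties.
\begin{enumerate}[(i)]
\item\label{ax-norm} If the range of $f$ lies in a finite-dimensional compact convex set $P\subset C$, then $\ind_C(f,U)$ is the classical fixed point index of $f$ on the open subset $U\cap P$ of $P$.
\item\label{ax-add} If $U_1,U_2\subset U$ are disjoint open sets whose union contains all fixed points of $f$, then $\ind_C(f,U)=\ind_C(f,U_1)+\ind_C(f,U_2)$. In particular, a map with nonzero index has a fixed point.
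\item\label{ax-hom} If $O\subset C\times[0,1]$ is open, $F\colon \overline O\to C$ is compact, and $F(x,t)\ne x$ on $\partial O$, then $\ind_C(F(\cdot,t),O_t)$ is independent of $t$. Here $O_t=\{x\colon (x,t)\in O\}$.
\item\label{ax-con} If $f$ is a compact map into a convex set $C'\subset C$, then $\ind_C(f,U)=\ind_{C'}(f,U\cap C')$.
\end{enumerate}
\end{theorem}

The degree of a compact field $h=\id-f$ on $\overline U\subset E$ at a point $b\notin h(\partial U)$ is $\deg(h,U,b)=\ind_E(f+b,U)$. By~\eqref{ax-norm} and~\eqref{ax-hom} it is the usual integer whenever $f$ is a uniform limit of finite-dimensional compact maps. We do not know whether it is an integer in all cases (Question~\ref{q-integer}). This makes no difference for its applications, among which are the following extensions of theorems of Borsuk, Schauder, and Leray. In each of them $E$ is an arbitrary Hausdorff topological vector space.

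\begin{theorem}\label{thm-borsuk}
Let $U=-U$ be an open neighborhood of $0$ in $E$. If a compact field $h$ on $\overline U$ satisfies $h(-x)=-h(x)\ne0$ on $\partial U$, then $\deg(h,U,0)\equiv1\pmod 2$.
\end{theorem}

\begin{theorem}\label{thm-domain}
An injective compact field on an open subset of $E$ is an open map.
\end{theorem}

\begin{theorem}\label{thm-jordan}
If $h$ is an injective compact field on a closed set $A\subset E$, then the sets of components of $E\setminus A$ and of $E\setminus h(A)$ have the same cardinality.
\end{theorem}

The closest earlier work is that of Cauty on Schauder's conjecture, according to which every compact self-map of a nonempty convex set has a fixed point. This statement follows from Theorem~\ref{thm-index} with $U=C$, and we claim no priority for it. Cauty's first proof~\cite{Cauty01} contains an error, as noted in~\cite{CautySurvey}. In a second approach he introduced algebraic absolute neighborhood retracts, asserted that they include all metrizable convex sets~\cite{Cauty05}, and constructed a fixed point index for them~\cite{Cauty09}; a passage to nonmetrizable spaces is described in~\cite{CautySurvey}. That assertion would give an integer-valued index on metrizable convex sets. However, it remains in doubt: Dobrowolski~\cite{Dobrowolski}, in a recent review which covers this approach, does not regard even Schauder's conjecture as settled. We use none of these results. To our knowledge, Theorems~\ref{thm-borsuk}--\ref{thm-jordan} have not been established before for general metrizable spaces either.

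We share with~\cite{Cauty05} the idea of approximating by chain maps rather than by continuous maps; in index theory it also appears in~\cite{SS}. Our approximations have finite coefficients and come from a different source. Because the arithmetic mean of $p$ points is cyclically symmetric, every mod $p$ cycle of high dimension near a compact set bounds nearby. Hence convex combinations of many points, which are uncontrolled in a general space, can be avoided.

Section~\ref{sec-chains} constructs the approximations, and Section~\ref{sec-index} derives Theorem~\ref{thm-index} from them. Theorems~\ref{thm-borsuk}--\ref{thm-jordan} are proved in Section~\ref{sec-fields}. Some remaining questions are collected in Section~\ref{sec-remarks}.

\section{Definitions and preliminary results}\label{sec-definitions}

An \emph{$F$-seminorm} on $E$ is a continuous subadditive function $\|\cdot\|\colon E\to[0,\infty)$ with $\|0\|=0$ and $\|tx\|\le\|x\|$ for $|t|\le1$. Every neighborhood of $0$ contains the unit ball of some $F$-seminorm, and positive multiples of $F$-seminorms are $F$-seminorms. The letter $W$ always denotes a balanced neighborhood of $0$.

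\begin{lemma}\label{lem-gap}
A compact field on a closed subset of $E$ is a closed map. If $Z$ is closed in $C\times[0,1]$ and $F\colon Z\to C$ is a compact map with $F(x,t)\ne x$ on $Z$, then there is $W$ such that $x-F(x,t)\notin W+W$ on $Z$.
\end{lemma}

\begin{proof}
If a net $x_i-f(x_i)$ converges to $z$, pass to a subnet along which $f(x_i)$ converges. Then $x_i$ converges to a point $x$ with $x-f(x)=z$. This proves the first claim. In the same way, a net in $Z$ with $x_i-F(x_i,t_i)\to0$ would have a cluster point $(x,t)\in Z$ with $F(x,t)=x$.
\end{proof}

Fix an integer $m\ge2$ and let $R=\Z/m$. Cohomology is singular, with coefficients in $R$ unless stated otherwise. For a closed set $S\subset X$ we write $H^*(X\mid S)=H^*(X,X\setminus S)$ and refer to $S$ as the \emph{support} of the classes in this group. The support can always be enlarged. Pullbacks are supported on preimages, and cup products on intersections.

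Let $\mu_n$ be the orientation class of $\R^n$, supported at the origin or on a closed ball, with $\mu_n\times\mu_{n'}=\mu_{n+n'}$. If $V\subset\R^n$ is open and $S\subset V$ is compact, then excision and enlargement of the support take any $\alpha\in H^n(V\mid S)$ to a multiple of $\mu_n$. The coefficient is denoted $\int_V\alpha$; it is the value of $\alpha$ on the fundamental class. It is additive over disjoint open sets, and does not change if $V$ is replaced by a smaller neighborhood of $S$.

\begin{lemma}\label{lem-fubini}
Let $Y$ be a topological space, $\Omega\subset Y\times\R^n$ an open set, and $\alpha\in H^n(\Omega\mid S)$. Suppose that $S$ is closed in $Y\times\R^n$ and has bounded projection to $\R^n$. Let $\lambda(z)$ be the integral of $\alpha$ over the slice of $\Omega$ above $z\in Y$.
\begin{enumerate}[(a)]
\item The function $\lambda$ is constant on the path components of $Y$.
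\item If $Y$ is open in $\R^{n'}$ and $\beta$ is a class of degree $n'$ on $Y$ with compact support, then $\int_\Omega\beta\smile\alpha=\int_Y\lambda\beta$. The same holds for $\alpha\smile\beta$ if the factors $Y$ and $\R^n$ are taken in the opposite order.
\end{enumerate}
\end{lemma}

\begin{proof}
By excision we may assume $\Omega=Y\times\R^n$. Enlarge $S$ to the product of $Y$ with a closed ball. By the suspension isomorphism, $\alpha$ then becomes the cross product of an element of $H^0(Y)$ with $\mu_n$. This element is $\lambda$, and both claims follow.
\end{proof}

The following objects will take the place of finite-dimensional maps.

\begin{definition}\label{def-kernel}
A \emph{kernel} on a space $X$ with values in $C$ is a triple $\cK=(S,\tau,e)$ where, for some $n\ge1$,
\begin{itemize}
\item $S\subset X\times\R^n$ is closed and has bounded projection to $\R^n$;
\item $\tau\in H^n(X\times\R^n\mid S)$ has integral $1$ over each slice $\{x\}\times\R^n$;
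\item $e\colon\R^n\to C$ is continuous.
\end{itemize}
Let $\cK(x)=\{e(y)\colon (x,y)\in S\}$, a nonempty set. The kernel is \emph{$W$-close} to a map $f$ on $A\subset X$ if $\cK(x)\subset f(x)+W$ for all $x\in A$.
\end{definition}

Kernels can be pulled back by continuous maps into $X$. We use substitution to denote pullbacks: for example, $\tau(e(y),y)$ is the pullback of $\tau$ under $y\mapsto(e(y),y)$.

Suppose that $U$ is open in $C$ and $\cK$ is a kernel on $\overline U$ with $x\notin\cK(x)$ for all $x\in\partial U$. The set $\{y\in e^{-1}(\overline U)\colon (e(y),y)\in S\}$ is compact and lies in $e^{-1}(U)$. Thus we can define
\begin{equation}\label{eq-I}
I(\cK,U)=\int_{e^{-1}(U)}\tau(e(y),y)\in R.
\end{equation}

\begin{lemma}\label{lem-compare}
Let $\cK=(S,\tau,e)$ and $\cK'=(S',\tau',e')$ be kernels on $\overline U$. Suppose that no point $x\in\partial U$ lies on a closed segment joining a point of $\cK(x)$ to a point of $\cK'(x)$. Put $x_t(y,y')=(1-t)e(y)+te'(y')$. Then for every $t\in[0,1]$
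\begin{equation}\label{eq-compare}
I(\cK,U)=\int_{x_t^{-1}(U)}\tau(x_t,y)\smile\tau'(x_t,y')=I(\cK',U).
\end{equation}
\end{lemma}

\begin{proof}
The set of $(t,y,y')$ with $x_t\in\overline U$, $(x_t,y)\in S$, and $(x_t,y')\in S'$ is compact. By assumption, $x_t\in U$ on this set. Hence the integral is independent of $t$ by Lemma~\ref{lem-fubini}(a). For $t=0$ the domain is $e^{-1}(U)\times\R^{n'}$ and the second factor has integral $1$ in the variable $y'$. By Lemma~\ref{lem-fubini}(b) the result is $I(\cK,U)$. Likewise, $t=1$ gives $I(\cK',U)$.
\end{proof}

The assumption of Lemma~\ref{lem-compare} holds if both kernels are $W$-close on $\partial U$ to a map $f$ such that
\begin{equation}\label{eq-gap}
x-f(x)\notin W+W\quad\text{for all } x\in\partial U.
\end{equation}

\section{Existence of chain approximations}\label{sec-chains}

That means restrict the homology of a space is classical~\cite{Eckmann, Sigmon}. We need a version for means defined only near the fibers of a map to $\R^N$. For $p=2$ and closed manifolds, a closely related statement was proved by Akopyan, Karasev and Volovikov~\cite[\S2]{AKV}, using an idea of Gromov.

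We recall three facts from the construction of the Steenrod operations~\cite[Chapters VII and VIII]{SE}. Let $p$ be a prime, $Q$ a compact polyhedron, and let $G=\Z/p$ permute the factors of $Q^p$ cyclically. Write $H^*_G$ for Borel cohomology with coefficients in $\F_p$, and $\iota^*\colon H_G^*(Q^p)\to H^*(BG)\otimes H^*(Q)$ for the restriction to the diagonal. Each $b\in H^j(Q;\F_p)$ has an external power $\mathsf Pb\in H_G^{pj}(Q^p)$.
\begin{enumerate}[(P1)]
\item If $\{b_i\}$ is a homogeneous basis of $H^*(Q;\F_p)$, then the classes $\mathsf Pb_i$ and the image of the transfer generate $H_G^*(Q^p)$ as an $H^*(BG)$-module.
\item The map $\iota^*$ vanishes on the image of the transfer.
\item If $b$ has degree $j$, then $\iota^*\mathsf Pb\equiv u_j\otimes b$ modulo $H^*(BG)\otimes H^{>j}(Q)$. Here $u_j\in H^{(p-1)j}(BG)$ depends only on $j$ and is not a zero divisor.
\end{enumerate}

\begin{lemma}\label{lem-mean}
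Let $\pi\colon Q\to\R^N$ be continuous, and let $O\subset Q^p$ be a $G$-invariant open neighborhood of
$Z=\{y\in Q^p\colon \pi(y_1)=\dots=\pi(y_p)\}$.
Suppose that $M\colon O\to Y$ is a $G$-invariant continuous map, and let $g(y)=M(y,\dots,y)$. Then $g_*\colon H_q(Q;\F_p)\to H_q(Y;\F_p)$ is zero for $q>N$.
\end{lemma}

\begin{proof}
Suppose that $a\in H^q(Y;\F_p)$ and $g^*a\ne0$. It suffices to show that $q\le N$.

The quotient of $(\R^N)^p$ by its diagonal is a representation of $G$ of dimension $(p-1)N$ without trivial summands. Its Euler class $u\in H^{(p-1)N}(BG)$ is therefore nonzero. The map $\pi$ induces an equivariant map from $Q^p$ to this representation, with zero set $Z$. Let $\theta\in H_G^{(p-1)N}(O\mid Z)$ be the pullback of the Thom class. Since $M$ is invariant, $M^*a$ is defined in $H^q_G(O)$. Let $\xi$ be the image of $\theta\smile M^*a$ under
\[
H_G^*(O\mid Z)\cong H_G^*(Q^p\mid Z)\to H_G^*(Q^p).
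\]
Then $\xi$ has degree $(p-1)N+q$, and $\iota^*\xi=u\otimes g^*a\ne0$.

By (P1) and (P2) we have $\iota^*\xi=\sum_i\gamma_i\,\iota^*\mathsf Pb_i$, where $\gamma_i\in H^*(BG)$ has degree $(p-1)N+q-p\deg b_i$. Let $j$ be the least degree of a class $b_i$ with $\gamma_i\ne0$. By (P3), the component of $\iota^*\xi$ in $H^*(BG)\otimes H^j(Q)$ is $\sum_{\deg b_i=j}\gamma_iu_j\otimes b_i\ne0$. Hence $j=q$. The corresponding $\gamma_i$ have degree $(p-1)(N-q)$, which must be nonnegative.
\end{proof}

For the rest of this section fix a nonempty compact set $K\subset C$ and an $F$-seminorm. A \emph{$t$-net} is a finite subset of $K$ such that the open $t$-balls about its points cover $K$. For $A\subset K$ let
\[
A^t=\{y\in C\colon \|y-a\|<t\text{ for some }a\in A\}.
\]
For a subset $X$ of a topological vector space, $\cS_*(X;R)$ is the complex of normalized singular chains of $X$ that lie in finite-dimensional subspaces. We write $|z|$ for the union of the images of the simplices occurring in a chain $z$. The oriented chain complex of a simplicial complex $\cM$ is $\cC_*(\cM;R)$. The default coefficient ring $R$ is often omitted.

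\begin{lemma}\label{lem-vanish}
Suppose that $K$ has a $t$-net with $N$ points. For every $A\subset K$ and every prime $p$, the inclusion $\cS_*(A^t;\F_p)\to\cS_*(A^{4pt};\F_p)$ is zero on homology in degrees greater than $N$.
\end{lemma}

\begin{proof}
Each homology class comes from a compact polyhedron $Q$ by a map $g\colon Q\to A^t\cap L$, where $L$ is a finite-dimensional subspace. Let $x_1,\dots,x_N$ be the net, and put
\[
\pi(y)=(\|g(y)-x_l\|)_{l=1}^N,\qquad
O=\{y\in Q^p\colon \|g(y_i)-g(y_j)\|<4t\text{ for all }i,j\}.
\]
Some coordinate of $\pi(y)$ is always less than $2t$, so $O$ contains the set $Z$ of Lemma~\ref{lem-mean}. On $O$ the mean $M(y)=p^{-1}\sum_i g(y_i)$ satisfies
\[
\|M(y)-g(y_1)\|\le\sum_{i=2}^p\|g(y_i)-g(y_1)\|<4(p-1)t.
\]
Thus $M$ maps $O$ into $Y=A^{4pt}\cap L$, and Lemma~\ref{lem-mean} applies.
\end{proof}

Write $m=p_1\cdots p_r$ as a product of primes, and let $c=4^rm$. The point of the next lemma is that its constant does not depend on the dimension of $\cM$.

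\begin{lemma}\label{lem-extend}
Suppose that $K$ has a $t$-net with $N$ points, and $A\subset K$. Let $\cM$ be a finite simplicial complex and $\cM'$ a subcomplex containing its $(N+1)$-skeleton. Then every chain map $\cC_*(\cM')\to\cS_*(A^t)$ extends to a chain map $\cC_*(\cM)\to\cS_*(A^{ct})$.
\end{lemma}

\begin{proof}
Let $s\ge t$, and let $\phi\colon\cC_*(\cM)\to\cS_*(A^s)$ be a degree-preserving linear extension of the given map. Its defect $\omega=\partial\phi-\phi\partial$ vanishes on $\cC_*(\cM')$ and anticommutes with $\partial$. Suppose that $\omega$ is divisible by $d$, and that $dp$ divides $m$ for a prime $p$. Since $dR/dpR\cong\F_p$, division by $d$ gives a map
\[
\overline\omega\colon\cC_*(\cM,\cM';\F_p)\to\cS_{*-1}(A^s;\F_p)
\]
which anticommutes with $\partial$. Its domain lies in degrees at least $N+2$. By Lemma~\ref{lem-vanish} it is zero on homology as a map into $\cS_*(A^{4ps};\F_p)$. Over a field this implies $\overline\omega=\partial\eta-\eta\partial$ for a degree-preserving linear map $\eta$ into that complex. Lift $\eta$ to $\widetilde\eta\colon\cC_*(\cM,\cM')\to\cS_*(A^{4ps})$. Then $\phi-d\widetilde\eta$ is an extension whose defect is divisible by $dp$.

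Start with the extension by zero, with $s=t$ and $d=1$, and apply this step with $p=p_1,\dots,p_r$. The final defect is divisible by $m$, hence zero.
\end{proof}

\begin{proposition}\label{prop-chain}
There exist $\delta\in(0,1)$, a $\delta$-net $\Gamma$, a finite-dimensional compact convex set $P\subset C$, and a chain map $\phi\colon\cC_*(\Delta)\to\cS_*(P)$, where $\Delta$ is the abstract simplex with vertex set $\Gamma$, such that
\begin{enumerate}[(a)]
\item $\phi(v)=v$ for all $v\in\Gamma$;
\item if $\sigma\subset\Gamma$ has diameter at most $2\delta$, then $\|y-v\|\le5$ for all $y\in|\phi(\sigma)|$ and $v\in\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a $1$-net $z_1,\dots,z_k$, and let $t_j=c^{1-j}$ for $1\le j\le k+1$. Let $N$ be the cardinality of some $t_{k+1}$-net. Next choose $\delta>0$ with $2\delta(N+1)<t_{k+1}$, and finally a $\delta$-net $\Gamma$. Let $\cM\subset\Delta$ consist of the simplices of diameter at most $2\delta$.

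For nonempty $J\subset\{1,\dots,k\}$ and for $\sigma\in\cM$ define
\[
K_J=\{x\in K\colon \|x-z_i\|<2\text{ for all }i\in J\},\qquad
J(\sigma)=\{i\colon\sigma\subset K_{\{i\}}\}.
\]
The set $J(\sigma)$ is nonempty because $2\delta<1$, and it can only grow when $\sigma$ is replaced by a face. We construct a chain map $\phi$ on $\cC_*(\cM)$ with
\begin{equation}\label{eq-carrier}
|\phi(\sigma)|\subset (K_{J(\sigma)})^{t_j},\quad\text{where } j=\#J(\sigma).
\end{equation}

Order $\Gamma$ linearly. If $\dim\sigma\le N+1$, let $\phi(\sigma)$ be the affine singular simplex with the vertices of $\sigma$ in this order. Its points are within $2\delta(N+1)$ of a vertex, so they lie even in $(K_{J(\sigma)})^{t_{k+1}}$.

The remaining simplices are treated by descending induction on $j=\#J(\sigma)$. Fix $J$ with $\#J=j$, and consider the subcomplex $\cM_J=\{\sigma\colon J(\sigma)\supset J\}$. Let $\cM_J'$ consist of its simplices with $\dim\sigma\le N+1$ or $J(\sigma)\ne J$. This is a subcomplex on which $\phi$ is already defined, with values in $\cS_*((K_J)^{t_{j+1}})$. Lemma~\ref{lem-extend} extends $\phi$ to $\cM_J$ with values in $\cS_*((K_J)^{t_j})$. The new simplices have $J(\sigma)=J$, so the extensions for different sets $J$ do not conflict. This proves~\eqref{eq-carrier}.

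The set $K_{J(\sigma)}$ contains $\sigma$ and has diameter at most $4$, while $t_j\le1$. Hence (b) holds. Let $P$ be the convex hull of the finitely many sets $|\phi(\sigma)|$, $\sigma\in\cM$. Since $P$ is acyclic, $\phi$ extends from $\cM$ to $\Delta$ with values in $\cS_*(P)$.
\end{proof}

\section{Existence of the index}\label{sec-index}

\begin{proposition}\label{prop-kernel}
Let $f\colon A\to C$ be a compact map, where either $A=X$ is an arbitrary space or $A$ is a closed subset of a normal space $X$. For every $W$ there is a kernel on $X$, with values in $C$, which is $W$-close to $f$ on $A$.
\end{proposition}

Here and below we disregard the trivial case $C=\varnothing$.

\begin{proof}
Let $K\subset C$ be a nonempty compact set containing $f(A)$. Choose an $F$-seminorm with $\{\|x\|<6\}\subset W$ and apply Proposition~\ref{prop-chain}. Identify $P$ with a convex subset of some $\R^n$, $n\ge 1$, and let $e\colon\R^n\to P$ be a retraction. We first construct a kernel on the geometric simplex $\Delta$, whose points have barycentric coordinates $w=(w_v)_{v\in\Gamma}$. With $\ell=\#\Gamma$, its support is the compact set
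\[
S=\bigcup_{\varnothing\ne\sigma\subset\Gamma}\{w\in\Delta\colon w_v\ge1/(2\ell)\text{ for all }v\in\sigma\}\times|\phi(\sigma)|.
\]

For each $w$ choose a vertex $\nu(w)$ with $w_{\nu(w)}\ge1/\ell$. For a singular simplex $s$ in $\Delta$ with vertices $s_0,\dots,s_q$ let
\[
\psi(s)=\phi([\nu(s_0),\dots,\nu(s_q)]),
\]
where an oriented simplex with a repeated vertex is zero. This defines a chain map $\psi\colon\cS_*(\Delta)\to\cS_*(P)$. Let $\Theta$ be the composition
\[
\cS_*(\Delta\times\R^n)\to\cS_*(\Delta)\otimes\cS_*(\R^n)
\xrightarrow{\psi\otimes1}\cS_*(P)\otimes\cS_*(\R^n)
\to\cS_*(P\times\R^n)\to\cS_*(\R^n).
\]
The unlabeled arrows are the Alexander--Whitney map, the shuffle map, and the map induced by $(z,y)\mapsto y-z$.

Call a singular simplex $(s,s')$ in $\Delta\times\R^n$ \emph{small} if each barycentric coordinate varies by at most $1/(2\ell)$ on $s$. In this case $w_{\nu(s_i)}\ge1/(2\ell)$ for every $i$ and every point $w$ of $s$. Consequently, $\{w\}\times|\psi(\widetilde s)|\subset S$ for every face $\widetilde s$ of $s$. If $(s,s')$ is small and misses $S$, it follows that $s'$ misses all the sets $|\psi(\widetilde s)|$, and so $\Theta(s,s')$ is a chain in $\R^n\setminus\{0\}$. Small simplices suffice to compute the cohomology of a pair. Thus we obtain a class
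\[
\tau=\Theta^*\mu_n\in H^n(\Delta\times\R^n\mid S).
\]
On the slice $\{w\}\times\R^n$ the map $\Theta$ is induced by the translation $y\mapsto y-\nu(w)$, so $\tau$ has integral $1$ there. Hence $(S,\tau,e)$ is a kernel on $\Delta$.

Define $\kappa\colon K\to\Delta$ by making $\kappa(x)_v$ proportional to $\max(0,\delta-\|x-v\|)$. If $(\kappa(x),y)\in S$, then $y\in|\phi(\sigma)|$ for a simplex $\sigma$ whose vertices are within $\delta$ of $x$. By Proposition~\ref{prop-chain}(b), $\|e(y)-x\|<6$. It remains to pull the kernel back by $\kappa\circ f$, after extending this map to $X$ by the Tietze theorem if $A\ne X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-index}]
By Lemma~\ref{lem-gap} there is $W$ satisfying~\eqref{eq-gap}. Let $\cK$ be a kernel which is $W$-close to $f$ on $\overline U$. The number $I(\cK,U)\in\Z/m$ is independent of these choices. Indeed, given $(W_1,\cK_1)$ and $(W_2,\cK_2)$, Lemma~\ref{lem-compare} compares each $\cK_i$ to a kernel that is $(W_1\cap W_2)$-close to $f$. Reducing $\tau$ modulo a divisor of $m$ gives a kernel with the same $S$ and $e$. Hence the numbers obtained for different $m$ are compatible, and they define $\ind_C(f,U)\in\widehat\Z$. It suffices to check each property modulo $m$.

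\eqref{ax-norm} Identify $P$ with a convex subset of $\R^n$. Let $e$ be a retraction onto $P$, let $S$ be the graph of $f$, and let $\tau$ be the pullback of $\mu_n$ under $(x,y)\mapsto y-f(x)$. Then~\eqref{eq-I} is the Brouwer degree of $y-f(e(y))$ on $e^{-1}(U)$, which is the classical index.

\eqref{ax-add} Choose $W$ so that $x-f(x)\notin W+W$ on $\overline U\setminus(U_1\cup U_2)$. This set contains $\partial U$, $\partial U_1$ and $\partial U_2$, so one kernel computes all three indices. The integrand in~\eqref{eq-I} is supported in $e^{-1}(U_1)\cup e^{-1}(U_2)$.

\eqref{ax-hom} Choose $W$ by Lemma~\ref{lem-gap} with $Z=\partial O$, and a kernel which is $W$-close to $F$ on $\overline O$. On the open set $\{(t,y)\colon (e(y),t)\in O\}$ the class $\tau((e(y),t),y)$ has compact support. Its slice integrals are the indices in question, and Lemma~\ref{lem-fubini}(a) applies.

\eqref{ax-con} Use a kernel with values in $C'$. Both indices are then given by the same integral.
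\end{proof}

\section{Odd and injective compact fields}\label{sec-fields}

In this section $C=E$ and $m=2$.

\begin{proof}[Proof of Theorem~\ref{thm-borsuk}]
Write $h=\id-f$. Choose an $F$-seminorm with $\{\|x\|<3\}\subset U$, and let $\chi(x)=\min(1,\max(0,\|x\|-1))$. The compact map $\chi(x)(f(x)-f(-x))/2$ agrees with $f$ on $\partial U$. By a linear homotopy we may therefore assume that $f$ is odd and vanishes on the closure of $U_0=\{\|x\|<1\}$. Its index on $U_0$ is $1$. It remains to show that its index on $U_1=U\setminus\overline{U_0}$ is even.

Choose $W$ satisfying~\eqref{eq-gap} for $U_1$, and a kernel $(S,\tau,e)$ which is $W$-close to $f$ on $\overline{U_1}$. Since $f$ is odd, the class $\tau(-x,y)$ and the map $-e$ form another such kernel. Apply~\eqref{eq-compare} to these two kernels with $t=1/2$, and write $x=(e(y)-e(y'))/2$. The index modulo $2$ equals
\[
\int_\Omega\alpha\smile T^*\alpha,\qquad\text{where }\ \Omega=x^{-1}(U_1),\quad\alpha=\tau(x,y),\quad T(y,y')=(y',y).
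\]
The involution $T$ acts freely on $\Omega$ because $0\notin U_1$.

Let $Z$ be the support of $\alpha$, so that $\Sigma=Z\cap TZ$ is compact. The external square $\mathsf P\alpha\in H^{2n}_{\Z/2}(\Omega^2\mid Z^2)$ is an equivariant lift of $\alpha\times\alpha$; see~\cite[Chapter VII]{SE} or~\cite[\S4.L]{Hatcher}. Pulling it back by the equivariant map $v\mapsto(v,Tv)$, we see that $\alpha\smile T^*\alpha$ comes from
\[
H^{2n}_{\Z/2}(\Omega\mid\Sigma)=H^{2n}(\Omega/T\mid\Sigma/T).
\]
The double covering $\Omega\to\Omega/T$ sends the mod $2$ fundamental class along $\Sigma$ to zero. Hence the integral vanishes.
\end{proof}

The invariance of domain follows by the classical argument.

\begin{proof}[Proof of Theorem~\ref{thm-domain}]
Let $h=\id-f$ be the field. After translations, it suffices to show that if $h(0)=0$, then $h(U)$ is a neighborhood of $0$ for every balanced open neighborhood $U$ of $0$ whose closure lies in the domain of $h$. The compact homotopy
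\[
F(x,t)=f\Big(\frac{x}{1+t}\Big)-f\Big(\frac{-tx}{1+t}\Big)
\]
joins $f$ to an odd map. It has no fixed points on $\partial U$ because $h$ is injective. By Theorem~\ref{thm-borsuk}, $\deg(h,U,0)\ne0$. Choose $W$ disjoint from $h(\partial U)$. For $b\in W$ the homotopy $f+tb$ gives $\deg(h,U,b)\ne0$, so $b\in h(U)$.
\end{proof}

The usual proof of the separation theorem extends $h$ and $h^{-1}$ to all of $E$ and applies Leray's product formula. Compact maps need not extend in our setting, but kernels do.

Suppose for now that $E$ is normal. Let $g=\id-f'$ be a compact field without zeros on a closed set $B$. Choose $W'$ with $g(B)\cap(W'+W')=\varnothing$, and a kernel $\cK'=(S',\tau',e')$ on $E$ which is $W'$-close to $f'$ on $B$. Every component $D'$ of $E\setminus B$ is open and path-connected, with $\partial D'\subset B$. Define
\[
w(g,D')=I(\cK',D')\in\F_2.
\]
As in Section~\ref{sec-index}, this does not depend on the choices. The class $\beta=\tau'(e'(y'),y')$ has compact support in $(e')^{-1}(E\setminus B)$, so $w(g,D')=0$ for all but finitely many $D'$. A kernel with constant $e'$ shows that for $a\notin B$
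\begin{equation}\label{eq-translation}
w(\id-a,D')=1\quad\text{if and only if}\quad a\in D'.
\end{equation}

\begin{lemma}\label{lem-product}
Let $E$, $B$ and $g$ be as above, and let $h$ be a compact field on a closed set $A$ with $h(A)\subset B$. Let $D$ be a component of $E\setminus A$. Then $b\mapsto w(h-b,D)$ is constant on each component $D'$ of $E\setminus B$. With any choice of points $b_{D'}\in D'$,
\begin{equation}\label{eq-product}
w(g\circ h,D)=\sum_{D'}w(h-b_{D'},D)\,w(g,D').
\end{equation}
\end{lemma}

\begin{proof}
Write $h=\id-f$, and let $\cK=(S,\tau,e)$ be a kernel on $E$ which is $W$-close to $f$ on $A$. Suppose that $b\colon Y\to E$ is a continuous map such that $b(Y)+W+W$ misses $B$. If $b(Y)$ lies in a compact subset of $E\setminus B$, this holds for all small $W$. Consider
\begin{equation}\label{eq-alpha}
\alpha=\tau(e(y)+b(z),y)\quad\text{on}\quad\Omega=\{(y,z)\colon e(y)+b(z)\in D\}.
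\end{equation}
If $x=e(y)+b(z)\in A$ and $(x,y)\in S$, then $h(x)\in b(z)+W$, which is impossible. So the support of $\alpha$ is closed in $\R^n\times Y$, and Lemma~\ref{lem-fubini} applies. The kernel $(S,\tau,e+b(z))$ shows that the slice integrals are $\lambda(z)=w(h-b(z),D)$. Taking $b$ to be a path in $D'$ proves the first claim.

Next, the class $\tau(x,y)\smile\tau'(x-e(y),y')$ and the map $e(y)+e'(y')$ form a kernel $\mathcal L$ on $E$, by Lemma~\ref{lem-fubini}(b). Its values are
\[
\mathcal L(x)=\{u+u'\colon u\in\cK(x),\ u'\in\cK'(x-u)\}.
\]
We claim that for small $W$ no point $x\in A$ lies on a segment from $\mathcal L(x)$ to $f(x)+f'(h(x))+W$. Otherwise, for arbitrarily small $W$ there are $x\in A$, $t\in[0,1]$, $u\in f(x)+W$, and $y'$ with $(x-u,y')\in S'$, such that
\[
h(x)-(1-t)e'(y')-tf'(h(x))\in W+W.
\]
Along a subnet, $t$, $y'$ and $f'(h(x))$ converge. Then $h(x)$ and $x-u$ converge to the same point $z\in B$. Since $S'$ is closed, $z$ lies on a segment from $\cK'(z)$ to $f'(z)$. This gives $g(z)\in W'$, a contradiction.

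We have $g\circ h=\id-(f+f'\circ h)$. By the claim and Lemma~\ref{lem-compare}, $w(g\circ h,D)=I(\mathcal L,D)$ for small $W$. Let $Y$ be an open neighborhood of the support of $\beta$ with compact closure in $(e')^{-1}(E\setminus B)$. Take $b=e'|_Y$ in~\eqref{eq-alpha}, with $W$ small enough for this as well. Substituting $x=e(y)+e'(y')$ in the class of $\mathcal L$ yields
\[
I(\mathcal L,D)=\int_\Omega\alpha\smile\beta=\int_Y\lambda\beta.
\]
On $Y\cap(e')^{-1}(D')$ the function $\lambda$ equals $w(h-b_{D'},D)$, and $\beta$ has integral $w(g,D')$. This proves~\eqref{eq-product}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-jordan}]
Write $h=\id-f$. By Lemma~\ref{lem-gap} the set $B=h(A)$ is closed and $h^{-1}$ is continuous. Thus $h^{-1}=\id+f\circ h^{-1}$ is a compact field on $B$. It suffices to show that $H_0(E\setminus A;\F_2)$ and $H_0(E\setminus B;\F_2)$ are isomorphic, since the components form bases of these vector spaces.

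If $E$ is normal, define
\[
\Phi_h\colon H_0(E\setminus B;\F_2)\to H_0(E\setminus A;\F_2),\qquad \Phi_h[b]=\sum_Dw(h-b,D)[D].
\]
For $a\notin A$, formulas~\eqref{eq-translation} and~\eqref{eq-product} with $g=h^{-1}-a$ give $\Phi_h\Phi_{h^{-1}}[a]=[a]$. By symmetry, $\Phi_h$ is an isomorphism.

In general, consider the directed family of $\sigma$-compact linear subspaces $E_0\subset E$ that contain $f(A)$. Each $E_0$ is regular and Lindel\"of, hence normal, and $h(A\cap E_0)=B\cap E_0$. So we have isomorphisms $H_0(E_0\setminus B;\F_2)\to H_0(E_0\setminus A;\F_2)$. They commute with the inclusions $E_0\subset E_1$. Indeed, for $b\in E_0\setminus B$ both images of $[b]$ can be computed from one kernel on $E_1$ with values in $E_0$, and~\eqref{eq-I} is additive over components. Every compact subset of $E$ lies in some $E_0$, so the direct limit is the required isomorphism.
\end{proof}

\section{Questions and remarks}\label{sec-remarks}

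\begin{question}\label{q-integer}
Is the index of Theorem~\ref{thm-index} always an ordinary integer?
\end{question}

The mean of $p$ points costs a factor of order $p$ in Lemma~\ref{lem-vanish}. As a result our kernels depend on $m$, and the proof gives no kernel with integer coefficients. One can obtain a rational-valued index with properties \eqref{ax-norm}--\eqref{ax-con} by composing with an additive map $\widehat\Z\to\mathbb Q$ that fixes $1$. Such maps exist because $\mathbb Q$ is divisible, but none is canonical.

\begin{question}
Do properties \eqref{ax-norm}--\eqref{ax-con} determine the index uniquely?
\end{question}

They do for uniform limits of finite-dimensional compact maps. In general a kernel does not come from a continuous map, so homotopy invariance cannot be applied to it directly.

\begin{question}
Is there an index of this kind on compact locally equiconnected spaces?
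\end{question}

These spaces are also covered by the assertions of~\cite{Cauty05, Cauty09}. Lemma~\ref{lem-compare} uses only a continuous choice of short paths between nearby points, which they possess. Lemma~\ref{lem-mean}, on the other hand, depends on the cyclic symmetry of the mean, and we know of no substitute for it.

\end{document}
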